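\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\newcommand\GG{\mathfrak G}
\newcommand\HH{\mathfrak H}
\newcommand\msf{\mathfrak m}
\newcommand\nsf{\mathfrak n}
\newcommand\psf{\mathsf p}
\newcommand\Prob{\mathsf{Pr}}
\newcommand\Ex{\mathsf E}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\ep{\varepsilon}
\newcommand\wt{\widetilde}
\newcommand\Ccal{\mathcal C}
\newcommand\Dcal{\mathcal D}
\newcommand\Ecal{\mathcal E}
\newcommand\Fcal{\mathcal F}
\newcommand\Scal{\mathcal S}
\DeclareMathOperator{\IM}{Im}
\numberwithin{equation}{section}
\newtheoremstyle{mythm}{9pt}{9pt}{\slshape}{0pt}{\bfseries}{}{ }
 {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\theoremstyle{mythm}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}

\begin{document}
\title[Absolutely continuous spectrum of lamplighter groups]
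{Absolutely continuous spectrum of lamplighter groups and percolation
on nonamenable Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any Cayley graph of a finitely generated nonamenable group $\GG$.
We show that for Bernoulli site or bond percolation on $X$ with any parameter
$\psf_c<\psf<1$, the expected spectral measure of the adjacency operator has an
absolutely continuous part, whose density is positive almost everywhere on
$[-2,2]$. Consequently, the simple switch--walk--switch random walk on a
lamplighter group $\HH\wr\GG$ has pure point spectrum precisely when
$1/|\HH|\le\psf_c$, and has absolutely continuous spectrum otherwise. For
simple random walk on nonamenable groups, this answers a question of Lehner,
Neuhauser and Woess and gives the converse of their pure point theorem.
The proof uses no recursion for Green functions, and it applies also when the
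infinite cluster is unique.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Percolation and lamplighter random walks}
Let $\GG$ be an infinite group with unit $e$ and a finite symmetric generating
set $S\not\ni e$. Write $d=|S|$, and let $X$ be the Cayley graph. In Bernoulli
site percolation, each vertex is open with probability $\psf\in(0,1)$,
independently of the others. As usual, $\theta(\psf)$ is the probability that
$e$ lies in an infinite open cluster, and $\psf_c$ is the critical parameter.

For a configuration $\omega$, let $A_\omega$ be the adjacency operator on
$\ell^2(\GG)$ of the graph formed by the edges with two open ends. Let
$\sigma^\omega_{x,y}$ be its spectral measures, so that
$\int t^n\,d\sigma^\omega_{x,y}(t)=\langle\delta_x,A_\omega^n\delta_y\rangle$.
The \emph{density of states} is the probability measure
$$
\nsf=\Ex_\psf\bigl(\sigma^\omega_{e,e}\bigr).
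$$
For bond percolation we use the same notation, with the graph of open edges.

Now let $\HH$ be a nontrivial finite group. Regard the uniform distributions
$\mu$ on $S$ and $\nu$ on $\HH$ as measures on the wreath product $\HH\wr\GG$.
The \emph{simple switch--walk--switch walk} has law $\wt\mu=\nu*\mu*\nu$. Its
\emph{Plancherel measure} $\msf$ is the spectral measure, at the identity, of
convolution by $\wt\mu$ on $\ell^2(\HH\wr\GG)$. {\sc Lehner, Neuhauser and
Woess}~\cite{LNW} proved that
\begin{equation}\label{eq:LNW}
\msf(B)=\nsf(d\cdot B)\qquad\text{for site percolation with }\psf=1/|\HH|.
\end{equation}
They also showed that if $\theta(1/|\HH|)=0$, then the convolution operator has
an orthonormal basis of finitely supported eigenfunctions. This explained the
pure point spectrum found for $\GG=\Z$ by {\sc Grigorchuk and
\.Zuk}~\cite{GrZu} and {\sc Dicks and Schick}~\cite{DiSc}.

\subsection{The supercritical phase}
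When $\theta(\psf)>0$, the finite clusters account for only a part of $\nsf$.
In \cite[\S4]{LNW} it is asked what the remaining spectrum looks like, and in
particular whether it has a continuous part.

{\sc Bordenave, Sen and Vir\'ag}~\cite{BSV} found a continuous part for
supercritical bond percolation on $\Z^2$ and on regular trees, and asked about
the regularity of the spectral measure on other nonamenable graphs. Their
methods bound the total mass of the atoms, and so do not separate singular
continuous from absolutely continuous measures.

On trees more is known. For $\psf$ close to $1$ the clusters themselves have
absolutely continuous spectrum, see {\sc Bordenave}~\cite{Bo}, while {\sc Becker
and Oltman}~\cite{BeOl} showed that they have none for $\psf$ slightly above
$\psf_c$. The work closest to ours is that of {\sc Bordiga, Cipolloni and
Salvi}~\cite{BCS}. They prove that the expected spectral measure of every
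supercritical Galton--Watson tree with finite mean has an absolutely continuous
part. Its density is positive almost everywhere on $[-2\sqrt M,2\sqrt M]$, where
$M$ is the maximal number of offspring. Their argument rests on the independence
of the subtrees, which makes the law of the Green function stationary for a
random walk on $\mathrm{SL}_2(\R)$. A general Cayley graph offers no such
structure.

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $\GG$ be nonamenable, and consider site or bond percolation on $X$ with
$\psf_c<\psf<1$. Then the absolutely continuous part of $\nsf$ has a density
which is strictly positive at Lebesgue almost every point of $[-2,2]$.
\end{thm}

No further assumption is made on the group or its generators. Thus the theorem
covers the whole supercritical phase for hyperbolic lattices, for
$\mathrm{SL}_3(\Z)$, for the product of a nonabelian free group with $\Z$, and
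for nonamenable torsion groups.

\begin{cor}\label{cor:equiv}
Let $\GG$ be nonamenable and $0<\psf<1$. For site or bond percolation, $\nsf$ is
purely atomic if $\psf\le\psf_c$, and has a nonzero absolutely continuous part
if $\psf>\psf_c$.
\end{cor}

\begin{proof}
By {\sc Benjamini, Lyons, Peres and Schramm}~\cite{BLPS}, $\theta(\psf_c)=0$ on
nonamenable Cayley graphs. So for $\psf\le\psf_c$, the measure $\nsf$ is carried
by the countable set of eigenvalues of finite graphs. The second statement is
contained in Theorem~\ref{thm:main}.
\end{proof}

Together with \eqref{eq:LNW} and the pure point theorem of \cite{LNW}, this
decides which of the lamplighter walks have pure point spectrum.

\begin{thm}\label{thm:lamp}
Let $\GG$ be nonamenable and let $\psf_c$ refer to site percolation on $X$.
The simple switch--walk--switch walk on $\HH\wr\GG$ has pure point spectrum if
and only if $|\HH|\ge1/\psf_c$. If $|\HH|<1/\psf_c$, then its absolutely
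continuous spectrum contains $[-2/d,2/d]$.
\end{thm}

\begin{cor}
For every finitely generated nonamenable $\GG$ and every nontrivial finite
$\HH$, one can choose $S$ so that this walk has nonempty absolutely continuous
spectrum.
\end{cor}

\begin{proof}
If $X$ has vertex isoperimetric constant $h$, then $\psf_c\le1/(1+h)$ by
{\sc Benjamini and Schramm}~\cite{BeSc}. Replacing $S$ by the ball of radius $n$,
without $e$, raises $1+h$ to at least $(1+h)^n$.
\end{proof}

Here is the idea of the proof of Theorem~\ref{thm:main}. On a set of energies
not charged by $\nsf$, all Green functions are real. We must then show that the
negative reciprocal $F$ of a diagonal Green function lies in $[-\ep,\ep]$ with
probability of order $\ep$. This reduction by spectral averaging is also used in
\cite{BCS}, as is an irrational rotation like the one which provides our initial
scale. The main work is to pass from each scale $\ep$ to a smaller one with a
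summable loss. For this we resample many vertices whose influence on $F$ is a
little below the new scale, and apply the central limit theorem.

Three facts make this possible. First, by nonamenability, vertices sampled along
random walks hardly interact (Lemma~\ref{lem:decay}). Second, there is a chain
of vertices leading away from the root whose consecutive members do not interact
too weakly (\S\ref{ssec:chain}). Third, destructive interference along the chain
is rare, even on the small event $|F|\le\ep$ (Proposition~\ref{pro:cancel}).
Therefore no range of influences is skipped.

The use of free sites and of Littlewood--Offord type estimates for Bernoulli
randomness goes back to {\sc Bourgain and Kenig}~\cite{BoKe} and {\sc Ding and
Smart}~\cite{DiSm}. Lemma~\ref{lem:decay} is a spectral analogue of Schramm's
bound for critical connection probabilities along a random walk, see \cite{Ko}.

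Section~\ref{sec:green} contains the estimates for Green functions, and
Section~\ref{sec:proof} proves Theorem~\ref{thm:main} for site percolation.
Section~\ref{sec:bond} treats bond percolation, and Section~\ref{sec:final}
lists what remains open.

\section{Green functions and switches}\label{sec:green}

In this section and the next we consider site percolation with
$\psf_c<\psf<1$, and suppose that Theorem~\ref{thm:main} fails. Then there is a
compact set $N\subset(-2,2)$ of positive Lebesgue measure with $\nsf(N)=0$.
The energy $E$ will be a random variable, uniform on $N$ and independent of all
other random objects in this section. Constants $c,C>0$ may change from line to
line. They depend only on $X$, $\psf$ and $N$, and never on the parameters $s$,
$n_0$, $n_*$ introduced later.

\subsection{Boundary values}
Let $\sigma$ be a measure on $\R$ with finite total variation $\|\sigma\|$.
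Its Cauchy transform $\hat\sigma(z)=\int(t-z)^{-1}d\sigma(t)$ has boundary values
almost everywhere, and they exceed $\lambda$ in modulus on a set of Lebesgue
measure at most $C\|\sigma\|/\lambda$; see \cite{AiWa}. Hence
\begin{equation}\label{eq:kolm}
\Ex\,|\hat\sigma(E+i0)|^{1/2}\le C\|\sigma\|^{1/2}.
\end{equation}
Write $R^\omega_z=(A_\omega-z)^{-1}$, and let $R^\omega(x,y)$ be the boundary
value of $R^\omega_z(x,y)$ at $E$. Almost surely, none of the measures
$|\sigma^\omega_{x,y}|$ charges $N$, so all $R^\omega(x,y)$ are real. The same
holds simultaneously for all finite modifications of $\omega$.

\begin{lem}\label{lem:aver}
Let $\omega^*$ be a random configuration, independent of $E$, whose law is
absolutely continuous with respect to Bernoulli percolation. Let
$F=-1/R^{\omega^*}(o,o)$ for a vertex $o$. Then
$$
\Prob[\,|F|\le\ep\,]\le C\ep\quad\text{for all }\ep>0,
\qquad\text{and}\qquad
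\lim_{\ep\to0}\ep^{-1}\Prob[\,|F|\le\ep\,]=0.
$$
\end{lem}

\begin{proof}
Fix $\omega^*$ and put $F(z)=-1/R_z^{\omega^*}(o,o)$. Adding a potential $v$ at
$o$ turns the diagonal Green function into $1/(v-F(z))$. Averaging over a centred
Cauchy variable $v$ of width $\ep$ gives $-1/(F(z)+i\ep)$. This is the Cauchy
transform of a probability measure $\sigma^\ep$ whose density on $N$ is
$\ep/\pi(F^2+\ep^2)$. The density is at least $1/2\pi\ep$ where $|F|\le\ep$, so
$\Prob[\,|F|\le\ep\,]\le C\ep\,\Ex\,\sigma^\ep(N)$.
As $\ep\to0$, the measure $\sigma^\ep$ tends weakly to
$\sigma^{\omega^*}_{o,o}$. Since $N$ is compact, $\sigma^\ep(N)\to0$ almost
surely.
\end{proof}

\subsection{Switches, and a random walk inside the clusters}\label{ssec:switch}
Mark each vertex with probability $\psf_0>0$, independently of each other and of
$\omega$, where $\psf(1-\psf_0)>\psf_c$. A \emph{switch} is a marked vertex
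without marked neighbours. It is \emph{on} if it is open and \emph{off}
otherwise; its \emph{bit} is $1$ or $0$ accordingly. Let $\Gamma$ be the graph
obtained from $\omega$ by turning all switches on.

The open unmarked vertices form a supercritical Bernoulli percolation $\omega'$.
We use the following result of {\sc Benjamini, Lyons and
Schramm}~\cite[Thm.~3.9]{BLS}: \emph{on a nonamenable Cayley graph, a Bernoulli
percolation $\omega'$ with infinite clusters contains a nonempty random subgraph
$\Phi$ with positive edge isoperimetric constant, such that the law of
$(\Phi,\omega')$ is $\GG$-invariant.} We take $\Phi$ conditionally independent
of everything else, given $\omega'$. We replace it by the empty graph when its
isoperimetric constant is below a small fixed number, chosen so that
$\Prob[e\in\Phi]$ remains positive.

The \emph{scenery} $\Scal$ consists of the marks, $\Gamma$ and $\Phi$.
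Given $\Scal$, the bits are independent Bernoulli variables with a common
parameter in $(0,1)$.

On $\Phi$ consider the random walk which crosses each incident edge of $\Phi$
with probability $1/2d$ and otherwise stays put. Its transition matrix $\kappa$,
extended by zero outside $\Phi$, is symmetric and nonnegative definite. By
Cheeger's inequality \cite[Ch.~6]{LyPe}, $\|\kappa\|\le\rho$ for a constant
$\rho<1$. We take $\rho$ at least as large as the norm of the transition operator
$P$ of simple random walk on $X$.

From now on we condition on $e\in\Phi$. Let $(Y_t)$ be the walk with transition
matrix $\kappa$ and $Y_0=e$. Given $\Scal$, it is independent of the bits. By the
mass transport principle \cite[Ch.~8]{LyPe} and the symmetry of $\kappa$, the
environment $(\Scal,\omega)$ seen from $Y_t$ is stationary and reversible.

For $x\in\Phi$, let $u(x)$ be a switch closest to $x$ in $\Gamma$, chosen by an
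equivariant rule, and let $r(x)$ be its distance from $x$ in $\Gamma$. Then
\begin{equation}\label{eq:tail}
\Prob[r(Y_t)>n]\le Ce^{-cn}.
\end{equation}
Indeed, by stationarity we may take $t=0$. Choose an open self-avoiding path of
length $n$ from $e$ as a function of $\omega$. It has $cn$ vertices with disjoint
neighbourhoods. Before the conditioning on $e\in\Phi$, these are switches
independently, each with a fixed positive probability.

Let $\Lambda_t$ be the ball in $X$ with centre $Y_t$ and radius $r(Y_t)+1$. It
contains $u(Y_t)$, its neighbours, and a shortest path in $\Gamma$ from $Y_t$ to
$u(Y_t)$. That path meets no other switch, and $\Phi$ contains no switch at all.

\subsection{Decay of the spectral measures}

\begin{lem}\label{lem:decay}
Let $(Z_i)$ be an independent simple random walk on $X$ from $e$. For all
$a,b\in\GG$,
$$
\Ex\,\bigl\|\sigma^\omega_{Z_ia,\,Y_tb}\bigr\|\le C\rho^{\,i+t}.
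$$
\end{lem}

\begin{proof}
Write $z=v+i\eta$ and $R_z=R_z^\omega$. We have
$\IM R_z(x,y)=\eta\sum_wR_z(x,w)\overline{R_z(y,w)}$. Since total variation is
weakly lower semicontinuous,
$$
\|\sigma^\omega_{x,y}\|\le\liminf_{\eta\to0}\frac\eta\pi
\int_\R\sum_w|R_z(x,w)|\,|R_z(y,w)|\,dv .
$$
Put $\phi_w(x)=|R_z(xa,w)|$ and $\psi_w(x)=|R_z(xb,w)|$. Remove the conditioning
on $e\in\Phi$, at the cost of a constant factor, and send mass
$P^i\phi_w(x)\cdot\kappa^t\psi_w(x)$ from $x$ to $w$. By the mass transport
principle,
$$
\Ex\sum_wP^i\phi_w(e)\cdot\kappa^t\psi_w(e)
=\Ex\,\langle P^i\phi_e,\kappa^t\psi_e\rangle
\le\rho^{\,i+t}\,\Ex\|R_z\delta_e\|^2 .
$$
Now use $\frac\eta\pi\int\|R_z\delta_e\|^2\,dv=1$ and Fatou's lemma.
\end{proof}

We may sum this bound over $a$ and $b$ in a ball whose radius is a small multiple
of $i+t$. Using \eqref{eq:tail} and $\|\sigma^\omega_{x,y}\|\le1$, we get
\begin{equation}\label{eq:decay}
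\Ex\max_{x\in\Lambda_0,\,y\in\Lambda_t}\|\sigma^\omega_{x,y}\|\le Ce^{-ct},
\qquad
\Ex\max_{y\in\Lambda_t}\|\sigma^\omega_{Z_ia,y}\|\le Ce^{-c(i+t)}.
\end{equation}

\begin{lem}\label{lem:ray}
There is a deterministic infinite induced path $e=\gamma_0,\gamma_1,\dots$ in
$X$ such that the set $K$ of vertices within distance $2$ of it satisfies
$$
\sum_{x\in K}\varphi_t(x)^{1/4}\le Ce^{-ct}\quad\text{for all }t,
\qquad\text{where}\quad
\varphi_t(x)=\Ex\max_{y\in\Lambda_t}\|\sigma^\omega_{x,y}\|.
$$
\end{lem}

\begin{proof}
By \eqref{eq:decay} and Jensen's inequality, the sum
$\sum_{i,t}\sum_{|a|\le2}e^{ct}\varphi_t(Z_ia)^{1/4}$ has finite expectation
when $c$ is small. Fix a trajectory of $Z$ with infinite range for which this
sum is finite. The subgraph induced by its range is infinite, connected and
locally finite. Take a geodesic ray from $e$ in that subgraph.
\end{proof}

Since $\|\sigma^\omega_{x,x}\|=1$, we have
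$\Prob[x\in\Lambda_t]\le\varphi_t(x)$. Thus $\Lambda_t$ meets $K$ with
probability at most $Ce^{-ct}$. By \eqref{eq:decay}, the same bound holds for the
probability that $\Lambda_t$ meets $\Lambda_0$.

\subsection{A path attached to the root}\label{ssec:path}
For $j\ge1$, let $W$ consist of the vertices $\gamma_i$ with $i>j$ and their
neighbours. As $j\to\infty$, this subset of $K$ decreases to the empty set.
Since $\sum_t\sum_{x\in K}\varphi_t(x)<\infty$, we can fix $j$ so that
\begin{equation}\label{eq:avoid}
\Prob[\Lambda_t\cap W=\emptyset\text{ for all }t]\ge9/10 .
\end{equation}
Our root is $o=\gamma_j$. It lies in $W$, while $\gamma_0,\dots,\gamma_{j-1}$
do not.

Let $s\ge1$. Obtain $\omega^s$ from $\omega$ by opening
$\gamma_0,\dots,\gamma_{j-1}$ and closing $\gamma_{j+1},\dots,\gamma_{j+s}$
together with all their neighbours. For $1\le\ell\le s$, obtain
$\omega^{s,\ell}$ from $\omega^s$ by opening
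$o,\gamma_{j+1},\dots,\gamma_{j+\ell}$. This attaches a dangling path of $\ell$
vertices to $o$. Only edges with both ends in $K$ are affected by these changes.

The \emph{ports} are $o$ and the switches outside $K$. No two of them are
adjacent. In $\omega^s$ we regard $o$ as being off. For a port $x$, let
$v_x=\delta_x$ if $x$ is on. If $x$ is off, let $v_x$ be the indicator of the
vertices to which it would be joined if it were turned on. Define
$$
M(x,y)=\langle v_x,R^{\omega^s}v_y\rangle
+E\cdot\mathbf 1[x=y\text{ and }x\text{ is off}].
$$
Let $M^0$ be the same expression with $R^\omega$ in place of $R^{\omega^s}$. It
makes sense for all pairs of switches, and on those it is equivariant.

By the Schur complement formula,
\begin{equation}\label{eq:F}
F:=-1/R^{\omega^{s,\ell}}(o,o)=M(o,o)+m_\ell\,,
\end{equation}
where $m_\ell$ is the diagonal Green function at the end of a path with $\ell$
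vertices. If $E=2\cos\vartheta$ with $0<\vartheta<\pi$, then
\begin{equation}\label{eq:path}
m_\ell=-\frac{\sin\ell\vartheta}{\sin(\ell+1)\vartheta}
=-\cos\vartheta+\sin\vartheta\,\cot(\ell+1)\vartheta .
\end{equation}

\subsection{Flipping switches}
Let $M'$ denote the matrix $M$ after the bits of a finite set $B$ of ports,
$o\notin B$, have been flipped. For ports $x,w\notin B$,
\begin{equation}\label{eq:schur}
M'(x,w)=M(x,w)-M(x,B)\,M(B,B)^{-1}M(B,w),
\end{equation}
provided the inverse exists. If $B=\{y\}$, then also
\begin{equation}\label{eq:pivot}
M'(x,y)=\pm M(x,y)/M(y,y),\qquad M'(y,y)=-1/M(y,y).
\end{equation}
To see this, first take $\IM z>0$ in place of $E$. Let $\hat A$ be the adjacency
operator with the finitely many ports in question turned on, and consider
$\ell^2$-solutions of $(\hat A-z)\psi=\phi$ with $\phi$ supported on those ports.
At a port which is on, call $\phi(x)$ the input and $\psi(x)$ the output. At a
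port which is off, call $-\psi(x)$ the input and $\phi(x)$ the output. Then $M$
maps inputs to outputs, and a flip exchanges one input with one output, up to
sign. Solving for the new outputs gives both formulas, and we let $z\to E$.

In particular, \eqref{eq:kolm} and \eqref{eq:pivot} show that for every fixed
configuration and every port $y\ne o$,
\begin{equation}\label{eq:diag}
\Ex\,|M(y,y)|^{\pm1/2}\le C .
\end{equation}
Put $\chi(y)=|M(y,y)|^{1/2}$ for these ports, and $\chi(o)=1$. The
\emph{coupling} of two distinct ports is
$$
g(x,y)=\frac{|M(x,y)|}{\chi(x)\chi(y)}\,.
$$
We set $g(x,y)=\infty$ if $x=y$ or if one of them is not a port. Note that
flipping $y$ changes $F$ by exactly $\pm g(o,y)^2$.

\begin{lem}\label{lem:flip}
Let $B\not\ni o$ be a finite set of ports. Put
$h(x)=\sum_{y\in B\setminus\{x\}}g(x,y)$, and suppose that
$h_*=\max_{y\in B}h(y)\le1/10$. Flip any subset $B'$ of $B$.

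\emph{(a)} For ports $x,w\notin B'$, possibly equal,
$$
\Bigl|M'(x,w)-M(x,w)+\sum_{y\in B'}\frac{M(x,y)M(y,w)}{M(y,y)}\Bigr|
\le2h_*\,h(x)h(w)\,\chi(x)\chi(w).
$$

\emph{(b)} For any distinct ports $x,w$ with $h(x),h(w)\le1/10$,
$$
|g'(x,w)-g(x,w)|\le C\,h(x)h(w)+C\,g(x,w)\bigl(h(x)+h(w)\bigr).
$$
\end{lem}

\begin{proof}
After division of its rows and columns by $\chi$, the matrix $M(B',B')$ is a
diagonal matrix of signs plus a matrix of norm at most $h_*$. Its inverse is
within $2h_*$ of that matrix of signs. Now (a) follows from \eqref{eq:schur}.

If $x,w\notin B'$, then (a) shows that $M(x,w)/\chi(x)\chi(w)$, with $\chi$
unchanged, moves by at most $2h(x)h(w)$. It also gives
$|\chi'(x)^2/\chi(x)^2-1|\le2h(x)^2$, and likewise for $w$. This proves (b) in
that case.

If $x\in B'$, flip $B'\setminus\{x,w\}$ first. Since $g(x,w)\le h(w)$, the
resulting coupling $g_1$ of $x$ and $w$ is at most $2h(w)\le1/5$. By
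\eqref{eq:schur} and \eqref{eq:pivot}, flipping $x$ multiplies it by
$|1\pm g_1^2|^{-1/2}$, or by $1$ if $w=o$. This change is within the stated
bound. If $w\in B'$, it is flipped in the same way.
\end{proof}

We close this section with a lower and an upper bound for couplings.

\begin{lem}\label{lem:lower}
Fix the configuration. Let $x\ne y$ be ports joined by a path of length at most
$n$ which is open in $\omega^s$ once $x$ and $y$ are turned on. Then, with
probability taken over $E$,
$$
\Prob\bigl[\,|M(x,y)|<e^{-\lambda}\bigr]\le Cn/\lambda\qquad(\lambda>0).
$$
The same holds for $M^0$, $\omega$ and any two distinct switches.
\end{lem}

\begin{proof}
Substitute $z=d(\zeta+1/\zeta)$ for $E$ in $M(x,y)$, and call the result
$f(\zeta)$, for $|\zeta|<1$. A point of the spectrum has the form
$t=2d\cos\alpha$ with $|\cos\alpha|\le1/2$, and
$$
\frac1{t-z}=\frac{-1}{2id\sin\alpha}
\Bigl(\frac1{1-\zeta e^{i\alpha}}-\frac1{1-\zeta e^{-i\alpha}}\Bigr).
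$$
So $f$ is the Cauchy transform of a measure on the circle with total variation at
most $C$. Hence $f$ lies in the Hardy space $H^{1/2}$, with norm at most $C$
\cite[Ch.~3]{Du}.

The numbers $\langle v_x,A^k_{\omega^s}v_y\rangle$ are nonnegative integers, and
one of them with $k\le n$ is nonzero. Thus the first nonzero Taylor coefficient
of $f$ has modulus at least $d^{-n-1}$. By Jensen's inequality for Hardy spaces,
the mean of $\log|f|$ over the circle is at least $-(n+1)\log d$. The mean of
$\log^+|f|$ is at most $C$, so that of $\log^-|f|$ is at most $Cn$. The image of
arc length under $\zeta\mapsto z$ has density bounded below on $N$, and Markov's
inequality completes the proof.
\end{proof}

\begin{lem}\label{lem:upper}
Let the walk $Y'$ follow $Y$ up to time $t_0\ge0$ and then continue
independently, given $\Scal$. For $t,t'\ge t_0$ put $y=u(Y_t)$, $y'=u(Y'_{t'})$
and $\tau=t+t'-2t_0$. Then
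\begin{gather*}
\Prob[g(o,y)>e^{-ct}]\le Ce^{-ct},\qquad
\Prob[g(y,y')>e^{-c\tau}]\le Ce^{-c\tau},\\
\Prob\bigl[y,y'\text{ are ports and }|M(y',y)-M^0(y',y)|>e^{-ct}\bigr]
\le Ce^{-ct}.
\end{gather*}
\end{lem}

\begin{proof}
The resolvent identity reads $R^{\omega^s}-R^\omega=-R^{\omega^s}VR^\omega$,
where $V$ has entries $0,\pm1$ and is supported on finitely many edges within
$K$. Let $x$ be $o$ or $y'$. Apply the Cauchy--Schwarz inequality and
\eqref{eq:kolm} in the variable $E$, and then Jensen's inequality and
Lemma~\ref{lem:ray}. On the event that $x$ and $y$ are ports, we find
$$
\Ex\,|M(x,y)-M^0(x,y)|^{1/4}\le C\sum_{w\in K}\varphi_t(w)^{1/4}\le Ce^{-ct}.
$$
This gives the third estimate. As $v_o$ is supported in $K$, we also have
$\Ex|M^0(o,y)|^{1/4}\le Ce^{-ct}$. Markov's inequality, \eqref{eq:diag} and
$\Prob[y\in K]\le Ce^{-ct}$ give the first estimate.

By stationarity and reversibility, the path from $Y_t$ back to $Y_{t_0}$ and on
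to $Y'_{t'}$, seen from $Y_t$, is distributed as $(Y_0,\dots,Y_\tau)$, jointly
with the environment. So \eqref{eq:decay} and \eqref{eq:kolm} bound both
$\Prob[y=y']$ and $\Ex(|M^0(y',y)|^{1/2};\,y\ne y')$ by $Ce^{-c\tau}$. By
symmetry we may assume $t\ge\tau/2$. The second estimate now follows, as did the
first, on the event that $y$ and $y'$ are ports.

The complement of that event has probability at most $Ce^{-c\min(t,t')}$. The
second estimate is to be read as restricted to the event that $y$ and $y'$ are
ports; where it is used, that event is guaranteed by the first estimate.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $n_0<n_*$ be integers and $k_*=\lceil n_*^{1.1}\rceil$. All inequalities
below hold when $n_0$ is large enough, uniformly in $s$ and $n_*$.

\subsection{A chain of switches}\label{ssec:chain}
Put $L_i=8^{100i}n_0$, and let $D_k=L_i^2$ for $L_i\le k<L_{i+1}$. Thus
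$ck^2\le D_k\le k^2$.

The \emph{free chain} is defined as follows. Let $x_{n_0}=Y_{n_0^3}$, and obtain
$x_{k+1}$ from $x_k$ by $D_k$ further steps of the walk. From each $x_k$ start an
independent \emph{side walk} with transition matrix $\kappa$. Let $y_k$ be the
image under $u$ of its position at time $D_k$.

The \emph{state} at step $k$ consists of $E$, the environment $(\Scal,\omega)$
and the side walk from $x_k$, all seen from $x_k$. All states have the same law
$\pi$. The transitions made at steps $L_i\le k<L_{i+1}$ have a common law, which
is invariant under time reversal.

Call such a transition \emph{good} if $y\ne y'$ and
$$
|M^0(y,y')|\ge\exp(-L_i^{2.01})
$$
for all four pairs in which $y$ is obtained by $u$ from the old side walk, and
$y'$ from the new one, each at time $L_i^2$ or $L_{i+1}^2$. This notion is
invariant under time reversal. Each such pair is joined in $\Gamma$ by a path of
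expected length at most $CL_i^2$ with no switch in its interior. By
Lemma~\ref{lem:lower} and \eqref{eq:decay}, the probability of a bad transition
is at most
$$
\beta_i=CL_i^{-0.01}=Cn_0^{-0.01}8^{-i}.
$$
The free chain makes many bad transitions. We avoid them by a pruning argument of
the kind used in \cite[Thm.~3.2]{BLS}.

\begin{lem}\label{lem:core}
Let $L_{i_*}>k_*$. There are sets of states $V_0\subset\dots\subset V_{i_*}$ with
$\pi(V_0)\ge1-Cn_0^{-0.01}$ and the following property. For $i<i_*$, a transition
of the $i$-th kind from any state in $V_i$ is good and ends in $V_i$ with
probability at least $1/4$.
\end{lem}

\begin{proof}
Let $V_{i_*}$ be the set of all states. Given $V_{i+1}$, remove from it all
states from which a good transition into the current set has probability less
than $1/4$. Repeat this countably often, and let $V_i$ be what is left. By
monotone convergence, $V_i$ has the required property.

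Consider the stationary probability of a good transition with both ends in the
current set. Initially it is at least $1-\beta_i-2\pi(V_{i+1}^c)$. By
reversibility, each round lowers it by at most half the measure of the states
removed. In the end it is at most $\pi(V_i)$. Therefore
$\pi(V_i^c)\le2\beta_i+4\pi(V_{i+1}^c)$, and
$\pi(V_0^c)\le2\sum_i4^i\beta_i\le Cn_0^{-0.01}$.
\end{proof}

The \emph{steered chain} starts like the free one. If its first state is in
$V_0$, then each transition of the $i$-th kind is conditioned to be good and to
end in $V_i$. Otherwise it runs freely. We write $\Prob$ for the steered model
and $\Prob_0$ for the free one.

\subsection{Samples and resampling}
In both models we add the following objects, for $n_0\le k\le k_*$.
\begin{itemize}
\item The \emph{cloud} $C_k$ is a list of $J_k=\lceil\exp k^{3/2}\rceil$
switches. The first is $y_k$. The others are obtained in the same way from
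further independent, unconditioned side walks starting at $x_k$.
\item The list $T_k$ consists of $\lceil\exp k^{5/2}\rceil$ samples from the law,
given $\Scal$, of $y_k$ in the \emph{free} chain. Given $\Scal$, they are
independent of each other and of everything else.
\end{itemize}
The members of $C_k$ and $T_k$ are the \emph{samples of generation} $k$. Under
$\Prob_0$, each of them is the image under $u$ of a walk at a time at least
$ck^3$.

Let $T=\bigcup_kT_k$, and obtain $\wt\omega$ from $\omega$ by resampling the bits
on $T$ independently. Finally, let $\ell$ be uniform on $\{1,\dots,s\}$ and $\xi$
uniform on $[0,1]$, both independent of everything else. Three properties are
immediate from the construction.
\begin{enumerate}
\item[(P1)] The law of $(E,\ell,\xi,\Scal,\wt\omega)$ is the same in both models,
and equals that of $(E,\ell,\xi,\Scal,\omega)$.
\item[(P2)] Under $\Prob_0$ and given $\Scal$, the bits of $\wt\omega$ are
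i.i.d.\ and independent of $E$, $\ell$, $\xi$, the chain and all samples.
\item[(P3)] If an event involves the chain and the clouds only up to generation
$k$, then its $\Prob$-probability is at most $4^k$ times its
$\Prob_0$-probability.
\end{enumerate}

For a constant $c_1>0$, let $\Ecal$ be the event that all samples are distinct
ports, and that the following hold for all relevant $k$ and for \emph{every}
assignment of bits on $T$:
\begin{gather}
g(o,x)+\sum_{y\in T\setminus\{x\}}g(x,y)\le e^{-c_1k^3}
\quad\text{for all samples $x$ of generation }k,\label{eq:E1}\\
g(x,x')\le e^{-c_1k^2}\quad\text{for distinct }x,x'\in C_k\cup\{y_{k+1}\},
\label{eq:E2}\\
g(y_k,y_{k+1})\ge\exp(-2k^{2.01}).\label{eq:E3}
\end{gather}
This event does not depend on $\ell$, $\xi$ or the resampled bits.

\begin{lem}\label{lem:env}
If $c_1$ is small enough, then $\Prob(\Ecal)\to1$ as $n_0\to\infty$, uniformly in
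$s$ and $n_*$.
\end{lem}

\begin{proof}
Consider first the original bits. We apply Lemma~\ref{lem:upper}, (P3) and a
union bound. With probability tending to $1$:
\begin{itemize}
\item every sample $x$ of generation $k$ is a port with $g(o,x)\le e^{-ck^3}$;
\item such an $x$ has coupling at most $e^{-c(k^3+k'^3)}$ with every other entry
of $T_{k'}$;
\item different entries of $C_k$ and $C_{k'}$, where $k\le k'$, have coupling at
most $e^{-ck'^2}$.
\end{itemize}
In each case the number of choices, and the factor from (P3), are negligible
against the failure probability. In particular, all samples are distinct.

In the same way, using also \eqref{eq:diag}, we may assume that
$|M(y_k,y_k)|\le e^{k^2}$ and that $M(y_k,y_{k+1})$ is within $e^{-ck^3}$ of
$M^0(y_k,y_{k+1})$. By Lemma~\ref{lem:core} we may assume that all transitions
are good. Then $g(y_k,y_{k+1})\ge\exp(-\frac32k^{2.01})$.

Now apply Lemma~\ref{lem:flip}(b) with $B=T$. We have $h(o)\le1/10$, and
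$h(x)\le e^{-ck^3}$ for $x$ of generation $k$. So after any flips on $T$, the
three upper bounds persist with a smaller $c$, and \eqref{eq:E3} holds. Summing
over $y\in T$ gives \eqref{eq:E1}.
\end{proof}

From here on $M$, $g$ and $F$ are computed from $\wt\omega$ instead of $\omega$.
By (P1), Lemma~\ref{lem:aver} applies to $F$, and the law of $F$ does not depend
on $n_*$. The \emph{level} of a port $y\ne o$ is
$$
\lambda(y)=-2\log g(o,y),
$$
so that flipping $y$ changes $F$ by $\pm e^{-\lambda(y)}$. Our scales are
$$
a_n=n^{13/4},\qquad I_n=(a_{n-1}+\xi,\;a_n+\xi\,],\qquad\ep_n=e^{-a_{n-3}}.
$$
Each of the differences between consecutive terms of $a_{n-3},\dots,a_{n+1}$ lies
between $n^{9/4}$ and $4n^{9/4}$. On $\Ecal$, by \eqref{eq:E1},
\begin{equation}\label{eq:far}
\lambda(y_k)>a_{n+1}+1\qquad\text{whenever }k\ge n^{1.1}-1 .
\end{equation}

For $n_0\le n\le n_*$, let $\Fcal_n$ be the event that \emph{some
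$k\in[n,n^{1.1}]$ has $\lambda(y_k)\le a_n+\xi$, and the largest such $k$ has
$\lambda(y_k)\in I_n$.} With the tent function
$\psi_\ep(x)=\ep^{-1}(1-|x|/\ep)^+$, put
$$
w_n=\Ex\bigl(\psi_{\ep_n}(F);\ \Ecal\cap\Fcal_n\bigr).
$$
We shall show that $w_n$ stays bounded away from zero.

The bits to be resampled will be selected by looking at the configuration. The
following observation makes this legitimate. Suppose that to every assignment $b$
of i.i.d.\ bits on a finite set, we attach a subset $B(b)$ of that set. The
\emph{cube} of $b$ consists of the assignments that agree with $b$ outside
$B(b)$. Call $b$ \emph{stable} if $B(\cdot)$ is constant on its cube. The cubes
of two stable assignments are equal or disjoint, and conditionally on such a
cube, the bits in $B(b)$ are still i.i.d.

On a cube we shall use the Berry--Esseen inequality. If $\varsigma$ is the
standard deviation of $\sum_yc_yb_y$, then the distribution function of this sum
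is within $C\max_y|c_y|/\varsigma$ of the normal one with the same mean and
variance.

\subsection{Cancellations are rare}
We say that there is a \emph{cancellation at} $k$ if
$$
g(o,y_{k+1})\le g(o,y_k)\,g(y_k,y_{k+1}).
$$
If there is none and $k\le n^{1.1}$, then on $\Ecal$ we get from \eqref{eq:E3}
\begin{equation}\label{eq:relay}
\lambda(y_{k+1})\le\lambda(y_k)+4k^{2.01}\le\lambda(y_k)+n^{9/4}.
\end{equation}

\begin{pro}\label{pro:cancel}
Let $n_0\le n\le n_*$, $n\le k\le n^{1.1}-1$ and $0<\ep\le\infty$. Let $\Ccal$ be
the event that there is a cancellation at $k$ and
$e^{-a_n-1}\le e^{-\lambda(y_k)}\le\ep J_k^{-2}$. Then
$$
\Prob\bigl[\Ecal,\ \Ccal,\ |F|\le\ep\bigr]
\le\exp(-k^{5/4})\;\Prob\bigl[\,|F|\le2\ep\bigr].
$$
\end{pro}

\begin{proof}
Write $J=J_k$, $w=y_{k+1}$ and $\eta=e^{-c_1k^2}$. Let $\Dcal$ be the event that
$o$, $w$ and the members of $C_k$ are distinct ports with all couplings at most
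$\eta$, and that \eqref{eq:E3} holds at $k$, all in the configuration
$\wt\omega$. Then $\Ecal\subset\Dcal$. By (P3) it suffices to prove
\begin{equation}\label{eq:goal}
\Prob_0\bigl[\Dcal,\ \Ccal,\ |F|\le\ep\bigr]
\le J^{-1/5}\,\Prob_0\bigl[\,|F|\le2\ep\bigr].
\end{equation}

The \emph{type} of $y\in C_k$ is the pair
$$
\bigl(\lfloor\xi+\log g(o,y)\rfloor,\ \lfloor\xi+\log g(y,w)\rfloor\bigr),
$$
infinite entries being allowed. Let $B$ consist of the members of $C_k$ with the
same type as $y_k$. We first discard two events.

The first is $|B|<\sqrt J$. On $\Dcal\cap\Ccal$, the type of $y_k$ belongs to a
fixed set of at most $k^6$ types. Condition on $E,\ell,\xi,\Scal,\wt\omega,x_k$
and $w$. This fixes $F$ and leaves the entries of $C_k$ i.i.d. By
exchangeability, the probability that the first entry has a given type, while
fewer than $\sqrt J$ entries have that type, is at most $J^{-1/2}$.

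The second is that one of the $2J$ numbers $\xi+\log g(o,y)$, $\xi+\log g(y,w)$
is within $\sqrt\eta$ of an integer. Given everything except $\xi$, this has
probability at most $4J\sqrt\eta$. Together, the two events contribute at most
$(k^6J^{-1/2}+4J\sqrt\eta)\,\Prob_0[\,|F|\le\ep]$ to the left side of
\eqref{eq:goal}.

Now condition on $E,\ell,\xi,\Scal$, the samples, and the bits of $\wt\omega$
outside $C_k$. By (P2), the bits on $C_k$ are i.i.d. Let $b$ be an assignment of
them in the remaining part of the event in \eqref{eq:goal}. Put
$\alpha=g(o,y_k)$ and $\beta=g(y_k,w)$, evaluated at $b$. In
Lemma~\ref{lem:flip} we have $h(o)\le3J\alpha$ and $h(w)\le3J\beta$, and
$h\le J\eta$ at all the ports involved. So throughout the cube of $b$, for every
$y\in C_k$,
\begin{align*}
|g'(o,y)-g(o,y)|&\le CJ^2\eta\,\bigl(\alpha+g(o,y)\bigr),\\
|g'(y,w)-g(y,w)|&\le CJ^2\eta\,\bigl(\beta+g(y,w)\bigr).
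\end{align*}
The thresholds which define the type of $y_k$ are within a factor $3$ of $\alpha$
and $\beta$, respectively. Since $J^2\eta$ is much smaller than $\sqrt\eta$, none
of them is crossed. Thus $b$ is stable.

By Lemma~\ref{lem:flip}(a) with both ports equal to $o$, the value of $F$ moves
by at most $CJ\alpha^2\le\ep$ on the cube. So $|F|\le2\ep$ on the whole cube.

By the same lemma for the ports $o$ and $w$, the quotient $M'(o,w)/\chi(w)$ is,
up to an error of at most $\alpha\beta$, an affine function of the bits in $B$.
Its coefficients have moduli between $\alpha\beta/9$ and $9\alpha\beta$. On the
cube, $\chi(w)$, $g(o,y_k)$ and $g(y_k,w)$ vary by factors of at most $2$. A
cancellation therefore forces this affine function into an interval of length
$C\alpha\beta$. By the Berry--Esseen inequality, that has conditional probability
at most $C|B|^{-1/2}\le CJ^{-1/4}$.

Summing over the disjoint cubes gives a contribution of at most
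$CJ^{-1/4}\Prob_0[\,|F|\le2\ep]$, and \eqref{eq:goal} follows.
\end{proof}

\subsection{Passing to a finer scale}

\begin{pro}\label{pro:smooth}
For $n_0\le n<n_*$,
$$
\Ex\bigl(\psi_{\ep_{n+1}}(F);\ \Ecal\cap\Fcal_n\bigr)\ge w_n-e^{-n}.
$$
\end{pro}

\begin{proof}
Call a sample \emph{relevant} if it is $y_k$ or a member of $T_k$ with
$n\le k\le n^{1.1}$. There are at most $\exp(2n^{2.75})$ of them. Let $B$ be the
set of relevant members of $T$ with level in $I_n$. Again we discard two events.

The first is that $\Ecal\cap\Fcal_n$ holds and $|B|<m:=\exp n^{2.4}$. Then for
some $k\ge n$, the level of $y_k$ is in $I_n$, while fewer than $m$ entries of
$T_k$ have their level there. Under $\Prob_0$ and given
$(E,\ell,\xi,\Scal,\wt\omega)$, the switch $y_k$ and the entries of $T_k$ are
i.i.d. So this has conditional probability at most $(m+1)\exp(-k^{5/2})$. By
(P3) and Lemma~\ref{lem:aver}, the contribution to $w_n$ is at most
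$$
C\sum_{k\ge n}4^k(m+1)\exp(-k^{5/2})\le e^{-n^2}.
$$

The second is that the level of a relevant sample is within $\exp(-n^{2.9})$ of
an endpoint of $I_n$. Integrating over $\xi$ first and using
Lemma~\ref{lem:aver}, we see that this too contributes at most $e^{-n^2}$.

Now condition on everything except the resampled bits on $T$. This determines
whether $\Ecal$ holds. Let $b$ be an assignment in the remaining part of
$\Ecal\cap\Fcal_n$. In Lemma~\ref{lem:flip} we have $h(x)\le e^{-c_1n^3}$ for
relevant $x$, by \eqref{eq:E1}, and
$$
h(o)\le|B|\,e^{-a_{n-1}/2}\le\exp(3n^{2.75})\,e^{-a_n/2}.
$$
Hence, throughout the cube of $b$ and for all relevant $x$,
$$
|g'(o,x)-g(o,x)|\le e^{-cn^3}\bigl(e^{-a_n/2}+g(o,x)\bigr).
$$
No relevant level can cross an endpoint of $I_n$. So $b$ is stable, and its cube
lies in $\Ecal\cap\Fcal_n$. Let $\mathcal U$ be the union of all these cubes. It
remains to show that
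\begin{equation}\label{eq:goal2}
\bigl|\Ex\bigl(\psi_{\ep_n}(F)-\psi_{\ep_{n+1}}(F);\ \mathcal U\bigr)\bigr|
\le2e^{-n^2}.
\end{equation}

Fix one cube and put $\iota=e^{-a_{n-1}}$. By Lemma~\ref{lem:flip}(a), $F$ is
within $\iota$ of an affine function of the bits in $B$, whose coefficients have
moduli in $[e^{-a_n-1},\iota]$. Let $\bar F$ and $\varsigma$ be the mean and the
standard deviation of that affine function. Since $|B|\ge m$,
$$
\varsigma\ge c\sqrt m\,e^{-a_n}\ge\exp(n^{9/4})\,\ep_n,
\qquad\text{while}\qquad
\iota\le\exp(-n^{9/4})\,\ep_{n+1}.
$$
The conditional distribution function of $F$ is within $C\iota/\varsigma$ of a
normal one, whose density has Lipschitz constant at most $\varsigma^{-2}$. The
function $\psi_\ep$ has integral $1$ and total variation $2/\ep$. Therefore
$$
\bigl|\Ex\bigl(\psi_{\ep_n}(F)-\psi_{\ep_{n+1}}(F)\mid\text{cube}\bigr)\bigr|
\le\frac{C\iota}{\varsigma\,\ep_{n+1}}+\frac{C\ep_n}{\varsigma^2}
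\le\frac C\varsigma\exp(-n^{9/4}).
$$

If $|\bar F|\le n^2\varsigma$, then $|F|+\ep_n\le2n^2\varsigma$ with conditional
probability at least $1/2$. Thus
$1/\varsigma\le4n^2\,\Ex\bigl((|F|+\ep_n)^{-1}\mid\text{cube}\bigr)$. By
Lemma~\ref{lem:aver}, $\Ex(|F|+\ep_n)^{-1}\le C\log(1/\ep_n)\le Cn^4$. So all
such cubes together contribute at most $Cn^6\exp(-n^{9/4})\le e^{-n^2}$.

If $|\bar F|>n^2\varsigma$, then by Hoeffding's inequality $|F|\le\ep_n$ has
conditional probability at most $2e^{-cn^4}$. As $1/\ep_{n+1}\le\exp n^{13/4}$,
both conditional expectations are then at most $e^{-n^2}$. This proves
\eqref{eq:goal2}.
\end{proof}

\begin{cor}\label{cor:step}
For $n_0\le n<n_*$ we have $w_{n+1}\ge w_n-2e^{-n}$.
\end{cor}

\begin{proof}
Suppose that $\Ecal\cap\Fcal_n$ holds, and let $k$ be the largest index in the
definition of $\Fcal_n$. By \eqref{eq:far}, $k\le n^{1.1}-1$.

If there is no cancellation at $k$, then $\lambda(y_{k+1})\le a_{n+1}+\xi$ by
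\eqref{eq:relay}. The largest $k'\le(n+1)^{1.1}$ with
$\lambda(y_{k'})\le a_{n+1}+\xi$ then satisfies $k<k'\le n^{1.1}$, again by
\eqref{eq:far}. Maximality of $k$ gives $\lambda(y_{k'})>a_n+\xi$. Hence
$\Fcal_{n+1}$ holds.

So on $(\Ecal\cap\Fcal_n)\setminus\Fcal_{n+1}$ there is a cancellation at some
$k\in[n,n^{1.1}-1]$ with $\lambda(y_k)\in I_n$. For such $k$ we have
$e^{-\lambda(y_k)}\le e^{-a_{n-1}}\le\ep_{n+1}J_k^{-2}$.
Proposition~\ref{pro:cancel} with $\ep=\ep_{n+1}$ and Lemma~\ref{lem:aver} yield
$$
\Ex\bigl(\psi_{\ep_{n+1}}(F);\ (\Ecal\cap\Fcal_n)\setminus\Fcal_{n+1}\bigr)
\le C\sum_{k\ge n}\exp(-k^{5/4})\le e^{-n}.
$$
Combine this with Proposition~\ref{pro:smooth}.
\end{proof}

\subsection{The initial scale, and the end of the proof}

\begin{lem}\label{lem:start}
There is a constant $c_0>0$ such that for every large $n_0$ one can choose $s$
with $w_{n_0}\ge c_0/4$ for all $n_*$.
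\end{lem}

\begin{proof}
Write $n=n_0$. The switch $y_n$ is not affected by the steering. By
\eqref{eq:avoid}, with probability at least $9/10-o(1)$ it is a port joined to
$o$ as required in Lemma~\ref{lem:lower}. The path runs through
$\gamma_{j-1},\dots,\gamma_0$, then along the walk, and then to the nearest
switch. Its expected length is at most $Cn^3$. Since $a_n/n^3\to\infty$,
Lemma~\ref{lem:lower} and \eqref{eq:diag} show that $\lambda(y_n)\le a_n$ with
probability at least $9/10-o(1)$.

Suppose that this event and $\Ecal$ hold, but $\Fcal_n$ does not. The largest
$k\in[n,n^{1.1}]$ with $\lambda(y_k)\le a_n+\xi$ then has
$\lambda(y_k)\le a_{n-1}+\xi$. By \eqref{eq:far} and \eqref{eq:relay}, there is
a cancellation at $k$. Proposition~\ref{pro:cancel} with $\ep=\infty$ shows that
this has probability $o(1)$.

By \eqref{eq:kolm}, there is a constant $C_0$ with
$\Prob[\,|M(o,o)|>C_0]\le1/10$. Using Lemma~\ref{lem:env}, we conclude that for
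large $n_0$, uniformly in $s$ and $n_*$,
\begin{equation}\label{eq:half}
\Prob\bigl[\Ecal,\ \Fcal_{n_0},\ |M(o,o)|\le C_0\bigr]\ge1/2 .
\end{equation}

For almost every $E$, the angle $\vartheta$ in \eqref{eq:path} is an irrational
multiple of $\pi$. By Weyl's theorem, the empirical distribution of
$m_1,\dots,m_s$ then tends to the Cauchy law with centre $-\cos\vartheta$ and
width $\sin\vartheta$. As $N$ is compact in $(-2,2)$, the density of that law is
at least $2c_0$ on $[-C_0-1,C_0+1]$, for a constant $c_0>0$ which does not depend
on $n_0$.

The translates of $\psi_{\ep_{n_0}}$ are uniformly bounded and equicontinuous.
So we can choose $s$ such that, with probability at least $3/4$ over $E$,
$$
\frac1s\sum_{\ell=1}^s\psi_{\ep_{n_0}}(x+m_\ell)\ge c_0
\qquad\text{for all }|x|\le C_0 .
$$
Neither $M(o,o)$ nor the event in \eqref{eq:half} involves $\ell$. By
\eqref{eq:F}, we get $w_{n_0}\ge c_0/4$.
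\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for site percolation]
Choose $n_0$ so large that all the preceding estimates hold and
$2\sum_{n\ge n_0}e^{-n}\le c_0/8$. Then fix $s$ by Lemma~\ref{lem:start}. By
Corollary~\ref{cor:step}, for every $n_*>n_0$,
$$
\ep_{n_*}^{-1}\,\Prob\bigl[\,|F|\le\ep_{n_*}\bigr]\ge w_{n_*}\ge c_0/8 .
$$
The law of $F$ does not depend on $n_*$, and $\ep_{n_*}\to0$ as $n_*\to\infty$.
This contradicts Lemma~\ref{lem:aver}.
\end{proof}

\section{Bond percolation}\label{sec:bond}

The percolation model entered the proof only through the definitions in
\S\ref{ssec:switch} and \S\ref{ssec:path}. We now give their bond versions.

\subsection{Switches}
Mark each half-edge of $X$ independently with probability $\psf_0>0$, where
$\psf(1-\psf_0)^2>\psf_c$. Call a vertex marked if all $d$ half-edges at it are
marked. The marked vertices are again i.i.d.\ and independent of $\omega$, and
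switches are defined as before. Let $\omega'$ consist of the open edges with both
halves unmarked. This is a supercritical Bernoulli bond percolation with no edge
at any switch, and we choose $\Phi$ inside it.

A switch is \emph{on} if some edge at it is open. For each switch which is off,
sample an independent copy of the states of its $d$ edges, conditioned on at
least one being open. Adding these open edges to $\omega$ gives $\Gamma$. Turning
a switch on means opening its edges in $\Gamma$, and turning it off means closing
them. Different switches have disjoint sets of edges. So, given $\Scal$, the bits
are i.i.d.\ with parameter $1-(1-\psf)^d\in(0,1)$.

\subsection{The path at the root}
Obtain $\omega^s$ by opening the edges of the path $\gamma_0,\dots,\gamma_{j-1}$,
and closing every edge with an end at or adjacent to one of
$\gamma_{j+1},\dots,\gamma_{j+s}$. Turning $o$ on means opening the edge
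$[\gamma_{j-1},o]$, so that $v_o=\delta_{\gamma_{j-1}}$. In $\omega^{s,\ell}$ we
open in addition the edges of the path $\gamma_{j-1},\dots,\gamma_{j+\ell}$.

With these definitions, a port which is off is an isolated vertex, and turning it
on joins it to a set of vertices that does not depend on the bits of the ports.
The modifications again affect only edges with both ends in $K$. Every statement
and proof in Sections~\ref{sec:green} and~\ref{sec:proof} now applies without
change, and Theorem~\ref{thm:main} is proved.\qed

\medskip
By \cite[\S3]{LNW}, the bond density of states at $\psf=1/|\HH|$ is, after
scaling by $1/d$, the Plancherel measure of the walk with lamps on the edges.
Theorem~\ref{thm:lamp} therefore holds for that walk too, with the critical
parameter of bond percolation.

\section{Final remarks}\label{sec:final}

\subsection{Averaged and individual spectra}
Theorem~\ref{thm:main} concerns the expectation of $\sigma^\omega_{e,e}$. By
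\cite{BeOl}, the analogous statement for the individual operators $A_\omega$
fails on trees near $\psf_c$. On the lamplighter group, however, the expectation
is itself a spectral measure. So Theorem~\ref{thm:lamp} gives absolutely
continuous spectrum for a single deterministic operator.

\subsection{The rest of the spectrum}
We have not shown that $\nsf$ has no singular continuous part, and we make no
claim outside $[-2,2]$. For bond percolation on trees, \cite{BCS} covers a larger
interval. Our interval is the spectrum of the infinite path, and the restriction
to it is needed only for the initial scale in Lemma~\ref{lem:start}. That lemma
is also the reason for taking $\mu$ uniform on $S$: otherwise the attached path
carries varying weights, and \eqref{eq:path} is lost.

\subsection{Amenable groups}
Nonamenability was used to obtain $\rho<1$ in Lemma~\ref{lem:decay}. This
exponential decay outweighs both the number of samples and the cost $4^k$ of
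steering the chain. We have no substitute for it on amenable groups, and the
present method gives no result for Euclidean lattices.

\end{document}
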